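\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\T}{^{\mathrm T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ex}[1]{\mathbf{E}\left[#1\right]}
\newcommand{\Prob}[1]{\mathbf{Pr}\left[#1\right]}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\dist}{dist}

\title{Short Paths on Totally Unimodular Polyhedra\\ with Arbitrary Side Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the polynomial Hirsch conjecture for totally unimodular polyhedra with a fixed number of arbitrary side constraints. More generally, suppose that the $m$ inequalities of a polyhedron split into a system with the $\delta$-distance property and a system of rank~$k$. We show that its diameter is at most $(2m/\delta)^{29(k+1)^2}$. The bound depends neither on the coefficients of the side constraints nor on the right-hand side. To our knowledge, no such bound was known even for network flow polytopes cut by one hyperplane.

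Our paths consist of shadow vertex paths whose starting objective is drawn at random from a normal cone, as in the work of Brunsch, Gro{\ss}wendt, and R\"oglin. Their analysis needs the whole constraint matrix to be well conditioned, and one side constraint can destroy this property. We get around this by using randomness on at most $k+1$ different scales.
\end{abstract}

\section{Introduction}

The diameter of a polyhedron is the diameter of the graph formed by its vertices and edges. It is a lower bound for the worst-case number of pivots of every variant of the simplex method. The polynomial Hirsch conjecture asserts that it is bounded by a polynomial in the number of inequalities. Dyer and Frieze~\cite{DF} proved this for totally unimodular constraint matrices, and their result has since been extended to all matrices that are well conditioned in the following sense~\cite{BDEHN,BR,DH}.

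\begin{definition}\label{def:delta}
Let $\delta\in(0,1]$. A matrix has the \emph{$\delta$-distance property} if, after its nonzero rows have been scaled to length~$1$, every row has distance either~$0$ or at least~$\delta$ from the span of any set of rows.
\end{definition}

Many linear programs are well conditioned except for a few rows. Examples are flow, assignment, and shortest path problems with budgets, and precedence constraints combined with knapsack constraints. The additional rows are called \emph{side constraints}, and their coefficients can be arbitrary. It has been known for more than thirty years that totally unimodular linear programs with a fixed number of side constraints can be solved in strongly polynomial time~\cite{NPT}. The diameter bounds above do not cover these programs. In this article we show that their diameter is polynomial as well.

\begin{theorem}\label{thm:main}
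Let $P=\{x\in\RR^n \mid Ax\le b,\ Cx\le f\}$ be a polyhedron with at least one vertex, and let~$m$ be the total number of inequalities. If~$A$ has the $\delta$-distance property and~$C$ has rank at most~$k$, then the diameter of~$P$ is at most
\[
  \left(\frac{2m}{\delta}\right)^{29(k+1)^2}.
\]
\end{theorem}

The entries of $b$, $C$, and~$f$ are arbitrary real numbers, and~$P$ may be degenerate or unbounded. Since only the rank of~$C$ matters, the theorem covers $k$ side equations as well as $k$ side inequalities. We have not tried to optimize the constant~$29$.

An integer matrix whose subdeterminants are at most~$\Delta$ in absolute value has the $\delta$-distance property for $\delta=1/(n\Delta^2)$ (see Lemma~\ref{lem:delta}). As $n\le m$, this gives the following result.

\begin{theorem}\label{thm:integer}
Let~$P$, $m$, and~$k$ be as above, and let~$A$ be an integer matrix with subdeterminants of absolute value at most~$\Delta\ge1$. Then the diameter of~$P$ is $(m\Delta)^{O((k+1)^2)}$. In particular, if~$A$ is totally unimodular, then it is $m^{O((k+1)^2)}$.
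\end{theorem}

These theorems do not follow from the known bounds by a change of coordinates. Consider the totally unimodular rows $a_1=(1,0)$, $a_2=(0,1)$, $a_3=(1,1)$ and the side row $a_4=(1,1+\tau)$ for a small $\tau>0$. The ratio
\[
  \frac{|\det(a_1,a_2)\cdot\det(a_3,a_4)|}{|\det(a_1,a_3)\cdot\det(a_2,a_4)|}=\tau
\]
is invariant under row scalings and invertible linear maps. For unit rows with the $\delta$-distance property, each of the four determinants has absolute value in $[\delta,1]$. Hence the four rows together have $\delta\le\sqrt\tau$ in every coordinate system.

\subsection{Related Work}

\paragraph{General polyhedra}
The original Hirsch bound of $m-n$ was refuted for polytopes by Santos~\cite{Santos}. Larman~\cite{Larman} proved an upper bound of $O(2^nm)$, and Kalai and Kleitman~\cite{KK} proved the bound $m^{\log_2 n+2}$. The latter was refined by Todd~\cite{Todd}, by Sukegawa~\cite{Sukegawa}, and recently by Liu, Ge, and Ye~\cite{LGY}. In all these refinements the exponent remains of order~$\log n$.

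According to Chen and Wiebe~\cite{CW}, OpenAI has recently reported polytopes whose diameter grows faster than every power of the number of facets. We have not examined that construction and do not use it. It would imply that Theorem~\ref{thm:main} cannot be improved to a bound that is also polynomial in~$k$, because every polyhedron is covered by the theorem with $k=n$ and $\delta=1$.

\paragraph{Well-conditioned matrices}
Network flow polytopes have polynomial diameter~\cite{Orlin} and even satisfy the Hirsch bound~\cite{BDF}. Bonifas et al.~\cite{BDEHN} gave a bound that is polynomial in~$n$ and~$\Delta$. Brunsch and R\"oglin~\cite{BR} introduced the parameter~$\delta$ and showed that the shadow vertex algorithm with random objectives finds paths of expected length $O(mn^2/\delta^2)$.

Building on this and on work of Eisenbrand and Vempala~\cite{EV}, Brunsch, Gro{\ss}wendt, and R\"oglin~\cite{BGR} solved linear programs with a number of pivots that is polynomial in $m$, $n$, and~$1/\delta$. Their algorithm repeatedly draws an objective from the normal cone of the current vertex, follows a shadow vertex path, and passes to a face. Its analysis rests on the $\delta$-distance property and the principle of deferred decisions. This scheme is the starting point of the present article.

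Dadush and H\"ahnle~\cite{DH} improved the diameter bound to $O(\frac{n^2}{\delta}\log\frac n\delta)$. They use exponentially distributed perturbations and compare the probability of being near a normal cone with the probability of being inside it. We use this comparison in Lemma~\ref{lem:near}.

\paragraph{Side constraints}
Norton, Plotkin, and Tardos~\cite{NPT} extended the strongly polynomial algorithm of Tardos~\cite{Tardos} to a constant number of additional rows and columns. Their method does not walk along edges. For minimum cost flows with one budget constraint, Holzhauser, Krumke, and Thielen~\cite{HKT} gave a network simplex method with pseudo-polynomial running time. Borgwardt, Grewe, and Lee~\cite{BGL} bounded the diameter of a $2$-sum, in which two systems are linked by one shared constraint, quadratically in the diameters of the summands. For the class in Theorem~\ref{thm:integer} with $\Delta=1$ and any fixed $k\ge1$, the only bounds we are aware of are quasi-polynomial or depend on the side coefficients.

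\paragraph{Circuit diameter}
A circuit walk may pass through the interior of the polyhedron, so it does not bound the diameter. Natura~\cite{Natura} proved that every polyhedron has polynomial circuit diameter. He uses the trapped variables of Dadush, Koh, Natura, and V\'egh~\cite{DKNV} together with an extrapolation step. We borrow both ideas in Section~\ref{sec:outer}.

\subsection{Our Contribution}

The core of our proof is a solution to the following \emph{escape problem}. We are given a vertex, an objective~$c$, and a direction~$h$ that improves~$c$. We have to find a $c$-monotone path to some constraint that blocks~$h$.

We first replace~$h$ by a direction~$g$ along which the slacks of the rows of~$A$ change on at most $k+1$ different scales. Then we run the shadow vertex algorithm. In the random starting objective, each tight row gets a weight that is roughly inverse to the rate at which its slack grows along~$g$. With this choice, the dual multipliers along the path stay bounded in terms of the same scales, whatever the side coefficients are.

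The main difficulty is that only the tight rows can be randomized. On a given scale they may span a small subspace, so the usual assumption of full-dimensional randomness fails. We prove a counting lemma that does without this assumption (Lemma~\ref{lem:near}). It shows that the path can only be long if it reaches a vertex with more tight rows on the scales of large weight. At such a vertex we restart, and this can happen only polynomially often.

Finally, we connect any two vertices by $O(m^3)$ escapes. In contrast to a circuit step, an escape gives us no control over where it ends. We handle this with a concave potential function, which decreases by a constant whenever an escape ends at a constraint that we have seen before. This reduction is valid for all non-degenerate polyhedra.

\subsection{Outline and Notation}

We write all inequalities of~$P$ as $a_i\T x\le b_i$ for $i\in[m]=\{1,\dots,m\}$, and we denote the slack by $s_i(x)=b_i-a_i\T x$. The set $M\subseteq[m]$ indexes the rows of~$A$, which we call \emph{main rows}. They are scaled to Euclidean norm~$1$. The other rows are the \emph{side rows}. For $I\subseteq[m]$, we denote by $\lin(I)$ and $\cone(I)$ the linear and the conic hull of $\{a_i\mid i\in I\}$.

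We may assume that $m\ge2$ and that~$k$ equals the rank of~$C$, so $k\le n\le m$. Throughout we set
\[
  N=2m/\delta .
\]
We will frequently use that $N\ge4$, $m\le N/2$, $k+1\le N$, and $1/\delta\le N$.

We assume that the system is \emph{non-degenerate}, by which we mean that the rows that are tight at any point of~$\RR^n$ are linearly independent. Appendix~\ref{app:degenerate} justifies this assumption. Every vertex~$x$ then has exactly~$n$ tight rows, and we denote their set by~$B_x$. For $J\subseteq[m]$ let~$P_J$ be the face of~$P$ on which the rows in~$J$ are tight.

Section~\ref{sec:algorithm} describes the algorithm and derives Theorem~\ref{thm:main} from a bound on the length of a single shadow vertex path. This bound is proved in Section~\ref{sec:analysis}. Appendices~\ref{app:delta} and~\ref{app:laplace} contain the elementary facts that we need about~$\delta$ and about the Laplace distribution.

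\section{Algorithm}\label{sec:algorithm}

We construct the path by a randomized algorithm that is given two vertices and the parameter~$\delta$. Only the number of its pivots is of interest here. In Section~\ref{sec:scales} we find a direction with few scales, and in Section~\ref{sec:escape} we use it to solve the escape problem. Section~\ref{sec:outer} combines escapes to a path between the given vertices.

\subsection{Choosing a Direction with Few Scales}\label{sec:scales}

Let $c,h\in\RR^n$ with $c\T h>0$, and let~$V$ be the span of~$c$ and the side rows. Then $\dim V\le k+1$.

\begin{lemma}\label{lem:scales}
There are a vector $g\in\RR^n$ and at most $k+1$ positive numbers~$\alpha_p$ with the following properties.
\begin{enumerate}
\item We have $c\T g=c\T h$, and $a_i\T g=a_i\T h$ for every side row~$i$.
\item For every main row~$i$, the number $a_i\T g$ is zero or has the same sign as $a_i\T h$.
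\item For every main row~$i$ with $a_i\T g\ne0$ there is an index~$p(i)$ such that
\[
  \delta\,\alpha_{p(i)}\le|a_i\T g|\le(k+1)\,\alpha_{p(i)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Call $y\in\RR^n$ \emph{elementary} if $Ay$ has inclusion-minimal support among the nonzero vectors in the image of~$A$. Every vector of a linear subspace is a sum of support-minimal vectors of this subspace whose nonzero entries have the same signs as its own~\cite{Rockafellar}. Hence we can write $h=h^0+h^1+\dots+h^s$, where $Ah^0=0$, the vectors $h^1,\dots,h^s$ are elementary, and every nonzero entry of~$Ah^p$ has the sign of the corresponding entry of~$Ah$.

We project this equation orthogonally onto~$V$ and apply Carath\'eodory's theorem for cones. This gives numbers $\gamma_p\ge0$, at most $k+1$ of them positive, such that $g=\sum_{p\ge0}\gamma_ph^p$ has the same projection as~$h$. The first two claims follow.

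For $p\ge1$ with $\gamma_p>0$ let $\alpha_p=\gamma_p\|Ah^p\|_\infty$. By Claim~\ref{it:elementary} of Lemma~\ref{lem:delta}, every nonzero entry of $\gamma_pAh^p$ has absolute value in $[\delta\alpha_p,\alpha_p]$. There is no cancellation in the sum $a_i\T g=\sum_p\gamma_pa_i\T h^p$. Thus the third claim holds if we let~$p(i)$ maximize~$\alpha_p$ among the nonzero terms of this sum.
\end{proof}

Let $\Gamma=N^{16}$. We sort the numbers~$\alpha_p$ increasingly and cut the sequence wherever the ratio of two consecutive terms exceeds~$\Gamma$. This yields blocks $1,\dots,r$, where possibly $r=0$. Let~$k_\ell$ be the size of block~$\ell$ and let~$\beta_\ell$ be its largest term. Then $k_1+\dots+k_r\le k+1$.

Let $\sigma_i=-a_i\T g$ be the rate at which the slack of row~$i$ grows along~$g$. \emph{Level~$\ell$} is the set~$M_\ell$ of all main rows~$i$ for which $\sigma_i>0$ and $\alpha_{p(i)}$ lies in block~$\ell$. By construction,
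\begin{align}
  \delta\,\Gamma^{1-k_\ell}\beta_\ell\le\sigma_i\le(k+1)\beta_\ell
    &\qquad\text{for } i\in M_\ell, \label{eq:level}\\
  \beta_{\ell'}\ge\Gamma\beta_\ell\quad\text{and}\quad\sigma_i\ge\delta\,\Gamma\beta_\ell
    &\qquad\text{for } \ell'>\ell \text{ and } i\in M_{\ell'}. \label{eq:gap}
\end{align}
We define the \emph{score} of a vertex~$x$ as
\[
  \Psi(x)=\sum_{\ell=1}^r\big|B_x\cap(M_1\cup\dots\cup M_\ell)\big| .
\]
It is an integer between~$0$ and $n(k+1)$.

\subsection{The Shadow Vertex Method}\label{sec:escape}

Assume now that the objective~$c$ is bounded from above on~$P$. Let~$x$ be a vertex that maximizes some objective~$w$ over a face~$P_J$. The \emph{shadow vertex path} for~$w$ and~$c$ on~$P_J$ starts at~$x$ and follows the maximizers of $w+tc$ while~$t$ grows from~$0$ to~$\infty$ (see~\cite{Borgwardt}).

We do not need general position for this. If the current vertex does not maximize~$c$ over~$P_J$, then let~$t$ be the largest value for which it maximizes $w+tc$. The face of all maximizers for this value of~$t$ contains an edge that leaves the current vertex and increases~$c$. We pivot along such an edge, which is bounded because~$c$ is bounded from above. Thus~$c$ increases strictly along the path, every vertex of the path maximizes $w+tc$ over~$P_J$ for some $t\ge0$, and the last vertex maximizes~$c$ over~$P_J$.

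Algorithm~\ref{alg:escape} solves the escape problem. We call one iteration of its loop a \emph{round}. A \emph{Laplace variable} is a real random variable with density $\varphi(t)=e^{-|t|}/2$.

\begin{algorithm}[ht]
\caption{Escape from the vertex $x$ with objective $c$ and direction $h$}\label{alg:escape}
\begin{algorithmic}[1]
\STATE Compute $g$, the rates $\sigma_i$, and the levels $M_1,\dots,M_r$ as in Section~\ref{sec:scales}.
\WHILE{$\sigma_i\ge0$ for all $i\in B_x$}
\STATE Let $J=\{i\in B_x\mid\sigma_i=0\}$, let $S$ be the set of side rows in $B_x\setminus J$, and let $K_\ell=B_x\cap(M_1\cup\dots\cup M_\ell)$ for $\ell\in[r]$.
\STATE Draw independent Laplace variables $\xi^\ell_i$ for $\ell\in[r]$ and $i\in K_\ell$, conditioned on $|\xi^\ell_i|<N$ for all of them.\label{line:draw}
\STATE Set $w=\sum_{i\in S}\frac{1}{\sigma_i}a_i+\sum_{\ell=1}^r\frac{1}{\beta_\ell}\sum_{i\in K_\ell}(N+\xi^\ell_i)\,a_i$.
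\STATE Follow the shadow vertex path for $w$ and $c$ on $P_J$ up to the first vertex $x'$ that has $\Psi(x')>\Psi(x)$ or a tight row $i\notin J$ with $\sigma_i\le0$. Replace $x$ by $x'$.\label{line:walk}
\ENDWHILE
\STATE Return $x$ and a row $j\in B_x$ with $\sigma_j<0$.
\end{algorithmic}
\end{algorithm}

The vector~$w$ is a positive combination of the rows in $B_x\setminus J$, so~$x$ maximizes it over~$P_J$. The vertex~$x'$ in Step~\ref{line:walk} exists. Indeed, $g$ is parallel to~$P_J$ and improves~$c$, so a maximizer of~$c$ over~$P_J$ has a tight row with $\sigma_i<0$. The following lemma is proved in Section~\ref{sec:analysis}.

\begin{lemma}\label{lem:round}
For every starting vertex, the expected number of pivots in a round is at most $N^{21(k+1)^2}$.
\end{lemma}

\begin{theorem}\label{thm:escape}
Let~$x$ be a vertex, let~$c$ be bounded from above on~$P$, and let $c\T h>0$. Algorithm~\ref{alg:escape} walks from~$x$ to a vertex~$x'$ and returns a row $j\in B_{x'}$ such that
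\begin{enumerate}
\item $c\T x'\ge c\T x$,
\item every row $i\in B_x$ with $a_i\T h=0$ is tight at~$x'$, and
\item $a_j\T h>0$.
\end{enumerate}
The expected number of pivots is at most $N^{24(k+1)^2}$.
\end{theorem}

\begin{proof}
The first claim holds because all pivots increase~$c$. By Lemma~\ref{lem:scales}, $a_i\T h=0$ implies $\sigma_i=0$. A tight row with this property therefore belongs to~$J$ in every round, which proves the second claim. The same lemma shows that $\sigma_j<0$ implies $a_j\T h>0$.

From one round to the next, either the set~$J$ grows, or it stays the same and the score grows. Hence there are at most $(n+1)(n(k+1)+1)\le N^3$ rounds. The bound now follows from Lemma~\ref{lem:round}.
\end{proof}

\subsection{Reaching the Target Vertex}\label{sec:outer}

Let~$u$ and~$v$ be the vertices that we want to connect. For $j\notin B_v$ let $y_j(x)=s_j(x)/s_j(v)$ be the slack of row~$j$ relative to its slack at the target~$v$. We maintain a set $L\subseteq B_v$ of \emph{locked} rows, which are kept tight, and a set $T\subseteq[m]\setminus B_v$ of \emph{trapped} rows, whose relative slacks are kept bounded.

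Let $\psi(y)=y+\min\{y,1/2\}$. For an affine function~$\gamma$ that is nonnegative on~$P$, we consider the potential
\[
  F(x)=\sum_{j\in T}\psi(y_j(x))+\gamma(x).
\]
It is concave, and it is nonnegative on~$P$. Its linearization at a vertex~$x$ is the affine function
\[
  F_x(x')=F(x)+\sum_{j\in T}\theta_j\cdot\big(y_j(x')-y_j(x)\big)+\gamma(x')-\gamma(x),
\]
where $\theta_j=2$ if $y_j(x)\le1/2$ and $\theta_j=1$ otherwise. By concavity, $F_x\ge F$.

For a point $z\in\RR^n$, a \emph{$(\gamma,z)$-step} from~$x$ is a call of Algorithm~\ref{alg:escape} with the objective $c=-\nabla F_x$ and the direction $h=z-x$. We call the step \emph{valid} if
\begin{equation}\label{eq:valid}
  s_i(x)=s_i(z)=0\ \text{ for } i\in L,\qquad
  y_j(z)\ge\tfrac12\ \text{ for } j\in T,\qquad
  F_x(z)<F_x(x).
\end{equation}
The point~$z$ does not have to lie in~$P$.

\begin{lemma}\label{lem:step}
A valid step from~$x$ ends at a vertex~$x'$ with $F(x')\le F(x)$ at which all locked rows are tight. The returned row~$j$ is not locked. If it is trapped, then $F(x')\le F(x)-1/2$.
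\end{lemma}

\begin{proof}
Since $F_x\ge F\ge0$ on~$P$, the objective~$c$ is bounded from above. Moreover, $c\T h=F_x(x)-F_x(z)>0$, so Theorem~\ref{thm:escape} applies. It yields $F(x')\le F_x(x')\le F_x(x)=F(x)$. Every locked row~$i$ satisfies $a_i\T h=0$. Hence it stays tight and differs from~$j$.

Let $j\in T$. From $a_j\T h>0$ we get $y_j(x)>y_j(z)\ge1/2$, and thus $\theta_j=1$. Since $y_j(x')=0$, row~$j$ contributes $\psi(y_j(x))-y_j(x)=1/2$ to $F_x(x')$, but it contributes~$0$ to $F(x')$. Every other row contributes at least as much to $F_x(x')$ as to $F(x')$. Therefore $F(x')\le F_x(x')-1/2\le F(x)-1/2$.
\end{proof}

We call a step \emph{successful} if the returned row is not trapped. Algorithm~\ref{alg:path} starts with $x=u$ and $L=T=\emptyset$ and repeats the following \emph{phase} until it stops. A phase ends immediately after its first successful step. The returned row is then added to~$L$ if it belongs to~$B_v$, and to~$T$ otherwise.

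\begin{algorithm}[ht]
\caption{One phase of the walk to the vertex $v$}\label{alg:path}
\begin{algorithmic}[1]
\STATE As long as $\sum_{j\in T}y_j(x)>2m$, perform $(0,v)$-steps.\label{line:cool}
\STATE If $x=v$, then stop.
\STATE Let $x^0=x$ and $z=v+\frac1{4m}(v-x^0)$, and define $\gamma(x')=12m^2\cdot\sum_{i\in B_v}s_i(x')\big/\sum_{i\in B_v}s_i(x^0)$.
\STATE Perform $(\gamma,z)$-steps until one of them is successful.\label{line:push}
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:outer}
All steps of Algorithm~\ref{alg:path} are valid, and the algorithm stops at~$v$ after at most $(m+1)(60m^2+2)$ steps.
\end{lemma}

\begin{proof}
Let $F^0(x)=\sum_{j\in T}\psi(y_j(x))$. We show by induction that, at the beginning of each phase, the locked rows are tight and $F^0(x)\le15m^2$. This is clear for the first phase.

In Line~\ref{line:cool} we have $z=v$ and $y_j(v)=1$, and
\[
  F_x(x)-F_x(v)=\sum_{j\in T}\theta_j\,(y_j(x)-1)\ge\sum_{j\in T}(y_j(x)-2)>0 .
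\]
Thus these steps are valid. Here $F=F^0$, so by Lemma~\ref{lem:step} there are at most $30m^2+1$ of them, and~$F^0$ does not increase.

If Line~\ref{line:push} is reached, then $x^0\ne v$, so the denominator in the definition of~$\gamma$ is positive. Moreover, $0\le y_j(x^0)\le2m$ for $j\in T$. Hence
\[
  y_j(z)=1+\frac{1-y_j(x^0)}{4m}\in\Big[\frac12,\frac54\Big]
  \qquad\text{and}\qquad
  \gamma(z)=-\frac{\gamma(x^0)}{4m}=-3m .
\]
The locked rows are tight at~$v$ and at~$x^0$, and therefore at~$z$. For every vertex~$x$ we have $y_j(x)\ge0$ and $\gamma(x)\ge0$, so
\[
  F_x(x)-F_x(z)\ge-2\cdot\tfrac54\cdot m+3m>0 .
\]
Thus the steps in Line~\ref{line:push} are valid as well. They start with $F(x^0)\le2m+m/2+12m^2\le15m^2$. So one of the first $30m^2+1$ of them is successful, and afterwards $F^0(x)\le F(x)\le15m^2$.

The row that is added to~$L$ or~$T$ at the end of a phase is tight at that moment. Adding it does not change $F^0(x)$, because $\psi(0)=0$. This completes the induction. Every phase in which the algorithm does not stop adds a new row to $L\cup T$, so there are at most $m+1$ phases.
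\end{proof}

We have $(m+1)(60m^2+2)\le(2m)^5\le N^5$ for $m\ge2$. By Theorem~\ref{thm:escape} and Lemma~\ref{lem:outer}, the algorithm walks from~$u$ to~$v$ along a path of expected length at most $N^{24(k+1)^2+5}\le N^{29(k+1)^2}$. In particular, a path of at most this length exists. This proves Theorem~\ref{thm:main}, up to the proof of Lemma~\ref{lem:round}.

\section{Analysis of the Shadow Vertex Algorithm}\label{sec:analysis}

We count the vertices of a round by counting their sets of tight main rows, one level at a time. The first two lemmas deal with a single level and involve only the polyhedron $Q=\{x\in\RR^n\mid Ax\le b\}$. We use the constants
\[
  \eta=N^{-3},\qquad\lambda=N^4,\qquad\eps=N^{-8}.
\]

\begin{definition}\label{def:extension}
Let~$\F$ be the family of all sets $I\subseteq M$ whose rows are tight at a common point of~$Q$. An \emph{extension} of $I_0\in\F$ is a set $I\subseteq M\setminus I_0$ with $I_0\cup I\in\F$. Its \emph{weight} with respect to a set $K\subseteq M$ is
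\[
  \omega(I)=\lambda^{\dim\lin(I_0\cup K)-|I_0|-|I|}.
\]
\end{definition}

By non-degeneracy, all members of~$\F$ are linearly independent. The next lemma bounds the total weight of the cones near a point that is random only in the directions given by~$K$.

\begin{lemma}\label{lem:near}
Let $I_0\in\F$, $K\subseteq M$, and $p\in\RR^n$, and let~$\xi_i$, $i\in K$, be independent Laplace variables. Then
\[
  \sum_{I}\omega(I)\cdot\Prob{\dist\Big(p+\sum_{i\in K}\xi_ia_i,\ \cone(I)+\lin(I_0)\Big)\le\eps}\le30,
\]
where the sum ranges over all extensions~$I$ of~$I_0$.
\end{lemma}

\begin{proof}
We first reduce to the case $I_0=\emptyset$. We restrict the system to the affine subspace on which~$I_0$ is tight, and we replace~$p$ and all rows by their projections onto $\lin(I_0)^\perp$. The inequalities whose rows are projected to zero hold on the whole subspace and occur in no extension, so we delete them. The remaining system is non-degenerate, and by Claim~\ref{it:project} of Lemma~\ref{lem:delta} its rows are $\delta$-separated in the sense of Appendix~\ref{app:delta}. Next we replace~$K$ by a maximal subset with linearly independent projections. We fix the other variables~$\xi_i$ and add their contribution to~$p$. From now on $I_0=\emptyset$, the set~$K$ is linearly independent, and $\omega(I)=\lambda^{|K|-|I|}$.

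For $I\in\F$ let
\[
  G=\lin(I\cup K),\qquad j=\dim G-|K|,\qquad q=\dim G-|I| .
\]
Then $\omega(I)=\lambda^{q-j}$ and $q+j\le\dim G\le n$. At most~$m^j$ subspaces~$G$ occur for a given value of~$j$. For each of them we fix a set~$K^+$ of~$j$ rows such that $K\cup K^+$ is a basis of~$G$. Let~$p_G$ be the projection of~$p$ onto~$G$. With additional independent Laplace variables~$\xi_i$, $i\in K^+$, we define the random point
\[
  u_G=p_G+\sum_{i\in K\cup K^+}\xi_ia_i\in G .
\]

Let~$Q_G$ be the relaxation of~$Q$ that keeps only the rows lying in~$G$. The rows of~$I$ are tight on a nonempty face of~$Q_G$. We choose a minimal nonempty face inside it and denote its set of tight rows by~$B(I)$. This set contains~$I$, and by non-degeneracy it is a basis of~$G$. An objective in the relative interior of $\cone(B(I))$ is maximized over~$Q_G$ exactly on the chosen face. Therefore different sets $B=B(I)$ for the same~$G$ span cones with disjoint relative interiors, and
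\begin{equation}\label{eq:disjoint}
  \sum_B\Prob{u_G\in\cone(B)}\le1 .
\end{equation}

Now fix $I\in\F$ and write $B=B(I)$. Let~$\mathcal E_I$ be the event that $p_G+\sum_{i\in K}\xi_ia_i$ has distance at most~$\eps$ from $\cone(I)$. It contains the event in the statement of the lemma, because projecting onto~$G$ does not increase distances. We claim that
\begin{equation}\label{eq:claim}
  \Prob{\mathcal E_I}\le e^2\cdot\Big(\frac{\eps}{\eta\delta}\Big)^q\cdot\eta^{-j}\cdot\Prob{u_G\in\cone(B)} .
\end{equation}

Choose a set $K'\subseteq K$ of size~$q$ such that $I\cup K'$ is a basis of~$G$. Following the principle of deferred decisions, we fix~$\xi_i$ for all $i\in K\setminus K'$. Let $Y\subseteq\RR^{K'}$ be the set of values of $(\xi_i)_{i\in K'}$ for which~$\mathcal E_I$ occurs. Suppose that~$Y$ is not empty, and pick $y\in Y$.

For any $y',y''\in Y$, the vector $\sum_{i\in K'}(y_i'-y_i'')a_i$ has distance at most~$2\eps$ from $\lin(I)$. By Claim~\ref{it:coefficients} of Lemma~\ref{lem:delta} for the basis $I\cup K'$, this implies $\|y'-y''\|_\infty\le2\eps/\delta\le\eta$. So~$Y$ lies in a cube of side length $2\eps/\delta$. Let $\varphi(y)=\prod_{i\in K'}\varphi(y_i)$. By Lemma~\ref{lem:laplace}, the conditional probability of~$\mathcal E_I$ is at most
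\[
  (2\eps/\delta)^q\cdot e^{q\eta}\cdot\varphi(y).
\]
On the other hand, consider the event that $|\xi_i-y_i|\le\eta$ for all $i\in K'$ and $|\xi_i|\le\eta$ for all $i\in K^+$. By the same lemma, its probability is at least
\[
  (2\eta)^q\cdot\eta^j\cdot e^{-(q+j)\eta}\cdot\varphi(y).
\]
If it occurs, then~$u_G$ has distance at most $\eps+n\eta\le2n\eta$ from $\cone(I)$, and hence it lies in
\[
  Z=\{u\in G\mid\dist(u,\cone(B))\le2n\eta\}.
\]
We divide the first bound by the second and use $(2q+j)\eta\le2n\eta\le1$. This gives
\[
  \Prob{\mathcal E_I}\le e\cdot\Big(\frac{\eps}{\eta\delta}\Big)^q\cdot\eta^{-j}\cdot\Prob{u_G\in Z}
\]
for the conditional probabilities. The inequality is trivial if~$Y$ is empty, so it also holds without conditioning.

By Claim~\ref{it:coefficients} of Lemma~\ref{lem:delta}, all coordinates of a point of~$Z$ in the basis~$B$ are at least $-2n\eta/\delta$. Thus $Z+s\subseteq\cone(B)$ for $s=(2n\eta/\delta)\sum_{i\in B}a_i$. We have $\|s\|\le2n^2\eta/\delta$. By the same claim, the coordinate vector of~$s$ in the basis $K\cup K^+$ has $\ell_1$-norm at most $2n^3\eta/\delta^2\le1$. Lemma~\ref{lem:laplace} now yields
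\[
  \Prob{u_G\in Z}\le e\cdot\Prob{u_G\in Z+s}\le e\cdot\Prob{u_G\in\cone(B)},
\]
which proves~\eqref{eq:claim}.

For given $G$, $q$, and~$B$, there are at most~$n^q$ sets~$I$ with $B(I)=B$. We sum~\eqref{eq:claim} over all~$I$ and apply~\eqref{eq:disjoint} to obtain
\[
  \sum_I\omega(I)\Prob{\mathcal E_I}
  \le e^2\sum_{j\ge0}\Big(\frac{m}{\eta\lambda}\Big)^j\sum_{q\ge0}\Big(\frac{n\lambda\eps}{\eta\delta}\Big)^q
  \le4e^2<30 .
\]
In the second inequality we used $m/(\eta\lambda)=m/N\le1/2$ and $n\lambda\eps/(\eta\delta)=n/(\delta N)\le1/2$.
\end{proof}

Along a shadow vertex path, the objective and the multipliers of the side rows move within the subspace~$V$. We have no bound on this movement. The next lemma shows that it suffices to bound the multipliers of the main rows.

\begin{definition}\label{def:exposed}
Let $I_0$, $K$, $p$, and $\xi=(\xi_i)_{i\in K}$ be as in Lemma~\ref{lem:near}, and let $R\ge N$. An extension~$I$ of~$I_0$ is \emph{$R$-exposed} with respect to $(K,p,\xi)$ if $\|\xi\|_\infty\le N$ and there is a vector $z\in[0,R]^I$ with
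\[
  \dist\Big(p+\sum_{i\in K}\xi_ia_i-\sum_{i\in I}z_ia_i,\ V+\lin(I_0)\Big)\le\frac\eps2 .
\]
\end{definition}

\begin{lemma}\label{lem:exposed}
The expected total weight of the $R$-exposed extensions of~$I_0$ is at most $30\,(N^{11}R)^{k+1}$.
\end{lemma}

\begin{proof}
Let~$\pi$ be the orthogonal projection onto $\lin(I_0)^\perp$. If~$I$ is $R$-exposed, then there is a point $v\in\pi(V)$ with
\[
  \Big\|\pi\Big(p+\sum_{i\in K}\xi_ia_i-\sum_{i\in I}z_ia_i\Big)-v\Big\|\le\frac\eps2 .
\]
It satisfies $\|v-\pi(p)\|\le mN+mR+\eps/2\le2NR$. The points of $\pi(V)$ with this property form a ball of radius at most $2NR$ in a space of dimension at most $k+1$, or the empty set. By the standard volume bound, this ball has an $(\eps/2)$-net of size at most
\[
  (1+8NR/\eps)^{k+1}\le(N^{11}R)^{k+1}.
\]
The net does not depend on~$\xi$ or~$I$. If~$v'$ is a net point closest to~$v$, then $p-v'+\sum_{i\in K}\xi_ia_i$ has distance at most~$\eps$ from $\cone(I)+\lin(I_0)$. The lemma follows by applying Lemma~\ref{lem:near} to $p-v'$ for every net point~$v'$.
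\end{proof}

We now consider a round of Algorithm~\ref{alg:escape} that starts at a fixed vertex~$x$, and we use the notation of the algorithm. Let $J_M=J\cap M$ and $\xi^\ell=(\xi_i^\ell)_{i\in K_\ell}$. For $\ell\in[r]$ we define
\[
  p_\ell=N\sum_{i\in K_\ell}a_i+\sum_{\ell'<\ell}\frac{\beta_\ell}{\beta_{\ell'}}\sum_{i\in K_{\ell'}}(N+\xi_i^{\ell'})\,a_i
  \qquad\text{and}\qquad
  R_\ell=N^6\,\Gamma^{k_\ell-1}.
\]
Note that~$p_\ell$ depends only on $\xi^1,\dots,\xi^{\ell-1}$.

\begin{definition}\label{def:admissible}
A sequence $(I_1,\dots,I_\ell)$ with $0\le\ell\le r$ is \emph{admissible} if, for every $j\in[\ell]$, the set~$I_j$ is an extension of $J_M\cup I_1\cup\dots\cup I_{j-1}$ that is $R_j$-exposed with respect to $(K_j,p_j,\xi^j)$.
\end{definition}

\begin{lemma}\label{lem:admissible}
Let~$x'$ be a vertex of the round other than the last one, and let $I_\ell=B_{x'}\cap M_\ell$. Then $B_{x'}\cap M=J_M\cup I_1\cup\dots\cup I_r$, and the sequence $(I_1,\dots,I_r)$ is admissible.
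\end{lemma}

\begin{proof}
Since the round does not end at~$x'$, all rows in $B_{x'}\setminus J$ have $\sigma_i>0$. This gives the first claim. The sets~$I_\ell$ are extensions as required because $x'\in Q$.

The vertex~$x'$ maximizes $w+tc$ over~$P_J$ for some $t\ge0$. Hence there are multipliers $z_i\ge0$ and $\nu_i\in\RR$ with
\begin{equation}\label{eq:optimal}
  w+tc=\sum_{i\in B_{x'}\setminus J}z_ia_i+\sum_{i\in J}\nu_ia_i .
\end{equation}
We take the inner product with~$-g$. Since $c\T g>0$ and $\sigma_i=0$ for $i\in J$, we obtain
\[
  \sum_{i\in B_{x'}\setminus J}z_i\sigma_i
  \le-w\T g
  =|S|+\sum_{\ell=1}^r\sum_{i\in K_\ell}(N+\xi_i^\ell)\frac{\sigma_i}{\beta_\ell}
  \le n+r\cdot n\cdot2N\cdot(k+1)\le N^5 .
\]
Here we used that $\sigma_i\le(k+1)\beta_\ell$ for $i\in K_\ell$ by~\eqref{eq:level}. All terms on the left are nonnegative, so $z_i\le N^5/\sigma_i$. Fix $\ell\in[r]$. With~\eqref{eq:level} and~\eqref{eq:gap} we get
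\[
  \beta_\ell z_i\le R_\ell\ \text{ for } i\in I_\ell
  \qquad\text{and}\qquad
  \beta_\ell z_i\le N^6/\Gamma\ \text{ for } i\in I_{\ell'} \text{ with } \ell'>\ell .
\]

Let $I_0=J_M\cup I_1\cup\dots\cup I_{\ell-1}$. We multiply~\eqref{eq:optimal} by~$\beta_\ell$ and discard the terms that involve~$c$, a side row, or a multiplier of a row in~$I_0$. All of them lie in $V+\lin(I_0)$. It follows that
\[
  p_\ell+\sum_{i\in K_\ell}\xi_i^\ell a_i-\sum_{i\in I_\ell}\beta_\ell z_ia_i+\rho\ \in\ V+\lin(I_0),
\]
where
\[
  \rho=\sum_{\ell'>\ell}\Big(\frac{\beta_\ell}{\beta_{\ell'}}\sum_{i\in K_{\ell'}}(N+\xi_i^{\ell'})\,a_i-\sum_{i\in I_{\ell'}}\beta_\ell z_ia_i\Big).
\]
By~\eqref{eq:gap} and the bound on the multipliers,
\[
  \|\rho\|\le\frac{r\cdot n\cdot2N}{\Gamma}+\frac{n\cdot N^6}{\Gamma}\le\frac{N^7}{\Gamma}=N^{-9}\le\frac\eps2 .
\]
Hence~$I_\ell$ is $R_\ell$-exposed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
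We first consider independent Laplace variables~$\xi_i^\ell$ without the conditioning in Step~\ref{line:draw}. Let
\[
  W_\ell=\sum_{(I_1,\dots,I_\ell)\text{ admissible}}\ \prod_{j=1}^\ell\lambda^{|K_j|-|I_1|-\dots-|I_j|},
\]
so that $W_0=1$. Whether a sequence of length $\ell-1$ is admissible depends only on $\xi^1,\dots,\xi^{\ell-1}$. We fix these variables, which also fixes~$p_\ell$, and consider an admissible sequence $(I_1,\dots,I_{\ell-1})$. Let $I_0=J_M\cup I_1\cup\dots\cup I_{\ell-1}$.

The sets~$J_M$ and~$K_\ell$ are disjoint subsets of the basis~$B_x$, so $\dim\lin(I_0\cup K_\ell)\ge|J_M|+|K_\ell|$. Therefore the weight of an extension~$I_\ell$ of~$I_0$ with respect to~$K_\ell$ satisfies
\[
  \omega(I_\ell)\ge\lambda^{|K_\ell|-|I_1|-\dots-|I_\ell|}.
\]
We apply Lemma~\ref{lem:exposed} to every admissible sequence of length $\ell-1$. Since $30\le N^3$ and $N^{11}R_\ell\le N^{17k_\ell}$, this gives
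\[
  \Ex{W_\ell\mid\xi^1,\dots,\xi^{\ell-1}}\le30\,(N^{11}R_\ell)^{k+1}\cdot W_{\ell-1}\le N^{20k_\ell(k+1)}\cdot W_{\ell-1}.
\]
As $k_1+\dots+k_r\le k+1$, we conclude that $\Ex{W_r}\le N^{20(k+1)^2}$.

There are at most $n(k+1)\le N^2/2$ variables~$\xi_i^\ell$. By Lemma~\ref{lem:laplace}, the condition in Step~\ref{line:draw} fails with probability at most $N^2e^{-N}/2\le1/2$. So the expectation of~$W_r$ under this condition is at most $2N^{20(k+1)^2}$.

The number of pivots of the round equals the number of its vertices~$x'$ other than the last one. By Lemma~\ref{lem:admissible}, each of them yields an admissible sequence $(I_1,\dots,I_r)$. This sequence contributes $\lambda^{\Psi(x)-\Psi(x')}$ to~$W_r$, which is at least~$1$ because the round does not end at~$x'$. The vertex~$x'$ is determined by its sequence and its set of tight side rows. The latter is linearly independent, so there are at most $(m+1)^k\le N^k$ choices for it. Thus the round has at most $N^kW_r$ pivots, and their expected number is at most
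\[
  2N^{k}\cdot N^{20(k+1)^2}\le N^{21(k+1)^2}.\qedhere
\]
\end{proof}

\section{Conclusions}

We have shown that the diameter of a polyhedron with the $\delta$-distance property remains polynomial in~$m$ and~$1/\delta$ when side constraints of fixed rank are added. One factor $k+1$ in the exponent is the number of scales, and the other one is the dimension of the net in Lemma~\ref{lem:exposed}. We do not know whether a bound of the form $F(k)\cdot(m/\delta)^{O(1)}$ holds for some function~$F$.

Our result has two further limitations. First, the algorithm uses the target vertex, and its objective changes from one escape to the next. Hence it bounds the diameter but not the monotone diameter, and it is not a pivot rule for solving linear programs. Second, it does not cover additional \emph{columns} with arbitrary entries, which are allowed in~\cite{NPT}. A single such column can change the slacks on many different scales, and then the proof of Lemma~\ref{lem:scales} breaks down.

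\begin{thebibliography}{99}

\bibitem{BDEHN} N.~Bonifas, M.~Di~Summa, F.~Eisenbrand, N.~H\"ahnle, and M.~Niemeier. On sub-determinants and the diameter of polyhedra. \emph{Discrete \& Computational Geometry} 52, 2014.

\bibitem{Borgwardt} K.~H. Borgwardt. \emph{The Simplex Method: A Probabilistic Analysis}. Springer, 1987.

\bibitem{BDF} S.~Borgwardt, J.~A. De~Loera, and E.~Finhold. The diameters of network-flow polytopes satisfy the Hirsch conjecture. \emph{Mathematical Programming} 171, 2018.

\bibitem{BGL} S.~Borgwardt, W.~Grewe, and J.~Lee. On the diameter of a 2-sum of polyhedra. arXiv:2311.02047, 2023.

\bibitem{BGR} T.~Brunsch, A.~Gro{\ss}wendt, and H.~R\"oglin. Solving totally unimodular LPs with the shadow vertex algorithm. \emph{STACS} 2015. arXiv:1412.5381.

\bibitem{BR} T.~Brunsch and H.~R\"oglin. Finding short paths on polytopes by the shadow vertex algorithm. \emph{ICALP} 2013.

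\bibitem{CW} Y.~Chen and A.~Wiebe. Non-realizability of 4091 topological prismatoids. arXiv:2611.38348, 2026.

\bibitem{DH} D.~Dadush and N.~H\"ahnle. On the shadow simplex method for curved polyhedra. \emph{Discrete \& Computational Geometry} 56, 2016.

\bibitem{DKNV} D.~Dadush, Z.~K. Koh, B.~Natura, and L.~A. V\'egh. On circuit diameter bounds via circuit imbalances. \emph{Mathematical Programming} 206, 2024.

\bibitem{DF} M.~Dyer and A.~Frieze. Random walks, totally unimodular matrices, and a randomised dual simplex algorithm. \emph{Mathematical Programming} 64, 1994.

\bibitem{EV} F.~Eisenbrand and S.~Vempala. Geometric random edge. \emph{Mathematical Programming} 164, 2017.

\bibitem{HKT} M.~Holzhauser, S.~O. Krumke, and C.~Thielen. A network simplex method for the budget-constrained minimum cost flow problem. arXiv:1607.02284, 2016.

\bibitem{KK} G.~Kalai and D.~J. Kleitman. A quasi-polynomial bound for the diameter of graphs of polyhedra. \emph{Bulletin of the AMS} 26, 1992.

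\bibitem{Larman} D.~G. Larman. Paths on polytopes. \emph{Proceedings of the London Mathematical Society} 20, 1970.

\bibitem{LGY} T.~Liu, D.~Ge, and Y.~Ye. A curved-path refinement of the Kalai--Kleitman diameter bound. arXiv:2609.33434, 2026.

\bibitem{Natura} B.~Natura. Circuit diameter of polyhedra is strongly polynomial. arXiv:2602.06958, 2026.

\bibitem{NPT} C.~H. Norton, S.~A. Plotkin, and \'E.~Tardos. Using separation algorithms in fixed dimension. \emph{Journal of Algorithms} 13, 1992.

\bibitem{Orlin} J.~B. Orlin. A polynomial time primal network simplex algorithm for minimum cost flows. \emph{Mathematical Programming} 78, 1997.

\bibitem{Rockafellar} R.~T. Rockafellar. The elementary vectors of a subspace of $R^N$. In \emph{Combinatorial Mathematics and its Applications}, University of North Carolina Press, 1969.

\bibitem{Santos} F.~Santos. A counterexample to the Hirsch conjecture. \emph{Annals of Mathematics} 176, 2012.

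\bibitem{Sukegawa} N.~Sukegawa. An asymptotically improved upper bound on the diameter of polyhedra. \emph{Discrete \& Computational Geometry} 62, 2019.

\bibitem{Tardos} \'E.~Tardos. A strongly polynomial algorithm to solve combinatorial linear programs. \emph{Operations Research} 34, 1986.

\bibitem{Todd} M.~J. Todd. An improved Kalai--Kleitman bound for the diameter of a polyhedron. \emph{SIAM Journal on Discrete Mathematics} 28, 2014.

\end{thebibliography}

\appendix

\section{The Parameter $\delta$}\label{app:delta}

We call vectors~$a_i$, $i\in M$, \emph{$\delta$-separated} if they have norm at most~$1$ and if $a_j\notin\lin(I)$ implies $\dist(a_j,\lin(I))\ge\delta$ for all $I\subseteq M$ and $j\in M$. The main rows are $\delta$-separated. The following facts are known in essence~\cite{BR,DH,EV}, and we include their short proofs.

\begin{lemma}\label{lem:delta}
Let the rows~$a_i$, $i\in M$, of a matrix~$A$ be $\delta$-separated.
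\begin{enumerate}
\item\label{it:coefficients} If~$I$ is linearly independent and $y=\sum_{i\in I}\mu_ia_i$, then $|\mu_i|\le\|y\|/\delta$ for all $i\in I$.
\item\label{it:project} For every $I_0\subseteq M$, the projections of the rows onto $\lin(I_0)^\perp$ are $\delta$-separated.
\item\label{it:elementary} If~$y$ is elementary and $a_i\T y\ne0$, then $|a_i\T y|\ge\delta\|Ay\|_\infty$.
\end{enumerate}
Furthermore, an integer matrix with~$n$ columns whose subdeterminants have absolute value at most $\Delta\ge1$ has the $\delta$-distance property for $\delta=1/(n\Delta^2)$.
\end{lemma}

\begin{proof}
The first claim follows from $\|y\|\ge\dist(y,\lin(I\setminus\{i\}))\ge|\mu_i|\delta$. For the second claim, note that projections do not increase norms, and that the distance of the projection of~$a_j$ from the projection of $\lin(I)$ equals $\dist(a_j,\lin(I\cup I_0))$.

For the third claim, let~$Z$ be the set of rows orthogonal to~$y$. Every row~$a_j$ lies in $\lin(Z\cup\{i\})$. Otherwise some vector~$y'$ would be orthogonal to the rows in $Z\cup\{i\}$ but not to~$a_j$, and~$Ay'$ would have a smaller nonempty support than~$Ay$. Write $a_j=\mu a_i+u$ with $u\in\lin(Z)$. Since $a_i\notin\lin(Z)$, we have $|\mu|\delta\le\dist(a_j,\lin(Z))\le1$. Thus $|a_j\T y|=|\mu|\cdot|a_i\T y|\le|a_i\T y|/\delta$.

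Finally, consider linearly independent rows $I\cup\{j\}$ of an integer matrix, where $j\notin I$. Choose columns that form an invertible square submatrix with these rows. The cofactors of row~$j$ in this submatrix, padded with zeros, form a vector~$y$ with $\|y\|\le\sqrt n\Delta$ that is orthogonal to the rows in~$I$ and satisfies $|a_j\T y|\ge1$. Hence $\dist(a_j,\lin(I))\ge1/(\sqrt n\Delta)$, and the statement follows from $\|a_j\|\le\sqrt n\Delta$.
\end{proof}

\section{The Laplace Distribution}\label{app:laplace}

\begin{lemma}\label{lem:laplace}
Let~$\xi$ be a vector of independent Laplace variables, and let~$\varphi$ be its density. Then $\varphi(y')\le e^{\|y'-y\|_1}\varphi(y)$ for all~$y$ and~$y'$. Consequently, $\Prob{\xi\in Z}\le e^{\|s\|_1}\Prob{\xi\in Z+s}$ for every measurable set~$Z$ and every vector~$s$. Moreover, $\Prob{|\xi_i|\ge t}=e^{-t}$ for $t\ge0$.
\end{lemma}

\begin{proof}
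The density is proportional to $e^{-\|y\|_1}$, so the first claim is the triangle inequality. The other two claims follow by integration.
\end{proof}

\section{Justification of the Non-Degeneracy Assumption}\label{app:degenerate}

For $\tau>0$ let~$P_\tau$ be the polyhedron with the right-hand sides $b_i+\tau^i$. It contains~$P$ and has the same rows, so~$m$, $k$, and~$\delta$ are unchanged.

\begin{lemma}
For all sufficiently small $\tau>0$, the system that defines~$P_\tau$ is non-degenerate, and the diameter of~$P$ is at most the diameter of~$P_\tau$.
\end{lemma}

\begin{proof}
For each of the finitely many linearly dependent sets of rows, fix a nontrivial relation $\sum_i\mu_ia_i=0$ among its members. These rows can only be tight at a common point if $\sum_i\mu_i(b_i+\tau^i)=0$. This is a nonzero polynomial in~$\tau$, so it does not vanish for small $\tau>0$.

For a set~$B$ of~$n$ linearly independent rows, let $x_B(\tau)$ be the point at which they are tight. If $x_B(0)\notin P$, then $x_B(\tau)\notin P_\tau$ for small~$\tau$ by continuity. Hence $x_B(\tau)\mapsto x_B(0)$ maps the vertices of~$P_\tau$ to vertices of~$P$. Adjacent vertices of~$P_\tau$ share $n-1$ linearly independent tight rows. Their images lie in a face of dimension at most~$1$, so they are equal or adjacent.

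It remains to show that the map is surjective. Let~$u$ be a vertex of~$P$, and let~$c$ be an objective that is maximized over~$P$ only at~$u$. Then~$c$ is a nonnegative combination of rows, so it is bounded from above on~$P_\tau$. It is maximized at a vertex $x_B(\tau)$ with $c\in\cone(B)$. Thus $x_B(0)$ maximizes~$c$ over~$P$, and therefore $x_B(0)=u$.
\end{proof}

\end{document}
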